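\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title[Ground states for the biharmonic NLS]{Uniqueness and non-degeneracy of ground states for the biharmonic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\geq5$, and for every subcritical exponent $p$, the ground state of $\Delta^2u+u=|u|^{p-2}u$ is unique up to translation and phase shift, radial and non-degenerate. This classifies the optimizers of the second-order Gagliardo--Nirenberg inequality. The problem has no small parameter, and the ground state changes sign infinitely often. We use the translation mode to remove the oscillating tail from the linearized quadratic form, which leaves a problem on a bounded interval with a maximum principle. Uniqueness follows by deforming the nonlinearity to a piecewise linear one.
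\end{abstract}

\maketitle

\section{Introduction}

Fourth-order dispersion appears in models of optical beams and pulses that go beyond the usual second-order approximation (see \cite{FIP}). After normalization, their standing waves solve
\begin{equation}\label{mixed}
\Delta^2u-\beta\Delta u+u=|u|^{p-2}u,\qquad u:\R^d\to\mathbb C.
\end{equation}
For instance, $-\Delta u+\epsilon\Delta^2u+u=|u|^{p-2}u$ rescales to \eqref{mixed} with $\beta=\epsilon^{-1/2}$. When the fourth-order term dominates, one arrives at the biharmonic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{BNLS}
\Delta^2u+u=|u|^{p-2}u.
\end{equation}

This is also the Euler--Lagrange equation of the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|u\|_{L^p}\leq C_{d,p}\|\Delta u\|_{L^2}^{\vartheta}\|u\|_{L^2}^{1-\vartheta},\qquad \vartheta=\frac{d(p-2)}{4p}.
\end{equation}
For this reason its ground states set the thresholds in the scattering and blow-up theory of the time-dependent equation \cite{BL,FIP,G,PS}. Their uniqueness and non-degeneracy are recorded as open problems by Boulenger and Lenzmann \cite[Appendix A]{BL}. Our aim is to settle both questions in all dimensions $d\geq5$.

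We first recall what is known. Choi, Hong and Seok \cite{CHS} treated higher-order equations with small higher-order coefficients by perturbation from the second-order ground state. For \eqref{mixed} this means large $\beta$; see also \cite{BCSN,BN}. When $\beta\geq2$, the linear operator is a product of two second-order operators with positive Green functions. Aceit\'on and Alarc\'on \cite{AA} recently proved uniqueness and non-degeneracy of positive solutions in this whole range, and Guo and Pu \cite{GP} did so independently for $\beta=2$. These proofs rest on positivity. It fails for \eqref{BNLS}, where both the Green function and the ground state oscillate. Even symmetry is delicate. The Fourier rearrangement of \cite{BL,LS} gives it when $p$ is an even integer, but no such $p>2$ is subcritical if $d\geq8$. For $\beta$ near $-2$, ground states can be non-radial \cite{LW}.

Unless stated otherwise, we assume that
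\begin{equation}\label{range}
d\geq5,\qquad 2<p<\frac{2d}{d-4}.
\end{equation}
A \emph{ground state} of \eqref{BNLS} is a solution that attains
\begin{equation}\label{quotient}
\mathcal C:=\inf_{u\in H^2\setminus\{0\}}\frac{\|u\|_*^2}{\|u\|_{L^p}^2},\qquad \|u\|_*^2:=\|\Delta u\|_{L^2}^2+\|u\|_{L^2}^2 .
\end{equation}
Equivalently, it minimizes the action on the Nehari manifold. For \eqref{mixed}, one adds $\beta\|\nabla u\|_{L^2}^2$ to the numerator. The linearization of \eqref{BNLS} at a real solution $Q$ consists of the operators
$$\cL^+=\Delta^2+1-(p-1)|Q|^{p-2},\qquad \cL^-=\Delta^2+1-|Q|^{p-2}.$$

\begin{thm}[Uniqueness and non-degeneracy]\label{main}
Assume \eqref{range}. There is a real-valued radial function $Q$ such that the ground states of \eqref{BNLS} are exactly $e^{i\alpha}Q(\cdot-x_0)$, where $\alpha\in\R$ and $x_0\in\R^d$. Moreover,
$$\Ker\cL^+=\operatorname{span}\{\partial_{x_1}Q,\dots,\partial_{x_d}Q\},\qquad \Ker\cL^-=\operatorname{span}\{Q\}.$$
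The optimizers of \eqref{GN} are exactly $aQ(\lambda(\cdot-x_0))$, where $a\in\mathbb C\setminus\{0\}$, $\lambda>0$ and $x_0\in\R^d$.
\end{thm}

The usual route to such a result, due to Kwong \cite{K} and, for nonlocal operators, to Frank and Lenzmann \cite{FL}, is the following. A radial element of $\Ker\cL^+$ is orthogonal to $Q$ and to $|Q|^{p-2}Q$. It also changes sign only once, and these facts are incompatible when $Q$ is positive and decreasing. Non-degeneracy then allows a continuation to a problem where uniqueness is known. In our case the functions involved have infinitely many zeros, so the orthogonality relations give no direct contradiction. We proceed as follows.

\begin{description}
\item[Step 1] Show that ground states are radial, by averaging the second variation over conformal vector fields on spheres. This device goes back to Lawson and Simons \cite{LaS}.
\item[Step 2] Show that a radial ground state decreases up to its first zero, and that its later oscillations are small.
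\item[Step 3] In suitable variables, the energy densities of $\cL^+$ in angular degrees zero and one differ by an increasing factor. Use this, together with the known solution in degree one, to bound the radial form from below by a form on a bounded interval.
\item[Step 4] Show that the new form has at most one negative direction. As in \cite{K,AA}, the comparison function comes from the logarithmic slope of the solution. It need not satisfy the required boundary inequality, and the main estimate (Lemma \ref{key}) absorbs the defect.
\item[Conclusion] Steps 2--4 apply to a class of convex nonlinearities. Deform the power to a piecewise linear function in this class, for which uniqueness is a linear question.
\end{description}

As an application, the perturbation scheme of \cite{CHS} can now be run from the opposite end $\epsilon=\infty$.

\begin{thm}[Dominant fourth-order dispersion]\label{application}
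Assume \eqref{range}. There exists $\beta_0>0$ such that for $|\beta|\leq\beta_0$, equation \eqref{mixed} has a real-valued radial ground state. It is unique up to translation and phase shift, and it is non-degenerate in the sense of Theorem \ref{main}.
\end{thm}

\begin{rem}
The condition $d\geq5$ is used only in Step 1. For $d=4$ and every $p>2$, our proof shows that the solution minimizing \eqref{quotient} among radial functions is unique up to phase, and that $\Ker\cL^+$ is as in Theorem \ref{main}. We do not prove symmetry for $d=4$. We do not treat $d\leq3$, or the remaining values $0<\beta<2$ in \eqref{mixed}.
\end{rem}

\subsection{Notations and standard facts}
For radial functions we use the variables
$$n=\frac d2,\qquad t=\frac{|x|^2}4,$$
and a prime on such a function denotes $d/dt$. Then
\begin{equation}\label{radialform}
\Delta u=tu''+nu',\qquad \Delta^2u=\big(t^{3-n}(t^{n-1}u)''\big)''.
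\end{equation}

Normalized minimizing sequences for \eqref{quotient} are precompact in $H^2$ up to translations, and ground states of \eqref{mixed} exist for $\beta>-2$ (see \cite{Li,BN}). Every $H^2$ solution of the nonlinear equations below belongs to $C^4\cap H^5$ and decays exponentially with its derivatives up to order four. This follows from the subcritical bootstrap and the exponential decay of the kernel of $(\Delta^2+m)^{-1}$, $m>0$. We also use the density of $C_c^\infty(\R^d\setminus\{0\})$ in $H^2(\R^d)$ for $d\geq4$.

\subsection{Organization of the paper}
Sections 2 and 3 carry out Steps 1 and 2. Section 4 contains the non-degeneracy estimates of Steps 3 and 4. Theorem \ref{main} is proved in Section 5, and Theorem \ref{application} in Section 6. Several differential identities are verified in the appendix.

\section{Radial symmetry of ground states}

We first remove the phase.

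\begin{lem}\label{phase}
Every ground state is real-valued up to a constant phase. At a real ground state $u$, we have $\Ker\cL^-=\operatorname{span}\{u\}$.
\end{lem}

\begin{proof}
If $u=a+ib$ is a ground state, then
$$\mathcal C\|u\|_{L^p}^2=\|a\|_*^2+\|b\|_*^2\geq\mathcal C\big(\|a^2\|_{L^{p/2}}+\|b^2\|_{L^{p/2}}\big)\geq\mathcal C\|u\|_{L^p}^2.$$
By the equality case of Minkowski's inequality, $a^2$ and $b^2$ are constant multiples of $|u|^2$. Applying this to $e^{i\pi/4}u$ gives the same for $ab$. Thus $u^2$ is a constant multiple of $|u|^2$, which proves the first claim.

Now let $u$ and $h$ be real. Since $\|u\|_{L^p}^{p-2}=\mathcal C$, H\"older's inequality gives
$$\int|u|^{p-2}h^2\leq\mathcal C\|h\|_{L^p}^2\leq\|h\|_*^2.$$
If $\cL^-h=0$, equality holds for both $h$ and $u+h$. So $h^2$ and $(u+h)^2$ are constant multiples of $u^2$, and $h$ is a multiple of $u$.
\end{proof}

Write $x=r\theta$ and $\Lambda=-\Delta_{\mathbb S^{d-1}}$. If $\mathcal Y$ is a normalized spherical harmonic with $\Lambda\mathcal Y=\lambda\mathcal Y$, then integration by parts gives, for $d\geq4$,
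\begin{equation}\label{sectors}
\|\Delta(f(r)\mathcal Y)\|_{L^2}^2=I_0(f)+2\lambda I_1(f)+\big(\lambda^2+2(d-4)\lambda\big)I_2(f),
\end{equation}
where
$$I_0=\int_0^\infty\Big(f_{rr}+\frac{d-1}rf_r\Big)^2r^{d-1}dr,\quad I_1=\int_0^\infty f_r^2r^{d-3}dr,\quad I_2=\int_0^\infty f^2r^{d-5}dr.$$

\begin{prop}[Radial symmetry]\label{symmetry}
If $d\geq5$, every real ground state $u$ is radial about some point.
\end{prop}

\begin{proof}
Translate $u$ so that $a\mapsto\int|x-a||u|^pdx$ is minimal at $a=0$. Then $\int\theta_i|u|^pdx=0$ for all $i$. Set
$$D_i=r\partial_{x_i}-x_i\partial_r,\qquad R_{ik}=x_i\partial_{x_k}-x_k\partial_{x_i}.$$
The second derivatives of $D_iu$ are $O(|x|^{-1})$ at the origin, so $D_iu\in H^2$. Integrating by parts on spheres,
$$\int|u|^{p-2}u\,D_iu=\frac{d-1}p\int\theta_i|u|^p=0.$$
Hence the second variation of \eqref{quotient} gives $\langle\cL^+D_iu,D_iu\rangle\geq0$. On the other hand, $\cL^+R_{ik}u=0$, and $\sum_i(D_iu)^2=\sum_{i<k}(R_{ik}u)^2$ pointwise. Subtracting, we obtain
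\begin{equation}\label{LS}
\sum_i\|\Delta D_iu\|_{L^2}^2-\sum_{i<k}\|\Delta R_{ik}u\|_{L^2}^2\geq0.
\end{equation}

Let $\mathcal Y$ have degree $\ell$, so that $\lambda=\ell(\ell+d-2)$. Then $D_i\mathcal Y+\ell\theta_i\mathcal Y$ is a spherical harmonic of degree $\ell-1$, and $\Lambda(\theta_i\mathcal Y)=(\lambda+d-1)\theta_i\mathcal Y-2D_i\mathcal Y$. Therefore
$$\Lambda D_i\mathcal Y=(\lambda-d+3)D_i\mathcal Y-2\lambda\theta_i\mathcal Y.$$
Since $\sum_i\theta_iD_i=0$, the rotation-invariant operators $\sum_iD_i^*\Lambda^mD_i$, $m=0,1,2$, act on $\mathcal Y$ as the scalars
$$\lambda,\qquad\lambda(\lambda-d+3),\qquad\lambda(\lambda-d+3)^2+4\lambda^2.$$
The corresponding scalars for the $R_{ik}$ are $\lambda,\lambda^2,\lambda^3$. Expand $u=\sum_\nu f_\nu(r)\mathcal Y_\nu$ and use \eqref{sectors}. The left side of \eqref{LS} equals
$$-\sum_\nu\lambda_\nu\Big\{2(d-3)I_1(f_\nu)+(d-5)(2\lambda_\nu+d-3)I_2(f_\nu)\Big\}.$$
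Hence $f_\nu=0$ whenever $\lambda_\nu>0$.
\end{proof}

\section{Shape of radial solutions}

In Sections 3--5 we only assume $d\geq4$, that is, $n\geq2$. Put $\gamma=p-2$. With the continuation argument in mind, we study
\begin{equation}\label{general}
\Delta^2u=g(u),
\end{equation}
where $g$ is odd, locally Lipschitz, $C^1$ away from $\pm\frac12$, and satisfies the following conditions.
\begin{itemize}
\item[(G1)] $g$ is convex on $[0,\infty)$, $g(1)=0$ and $g'(1)=\gamma$.
\item[(G2)] $sg'(s)/g(s)$ is nonincreasing on $(1,\infty)$.
\item[(G3)] Either $g'\leq0$ on $(0,\frac12)$, or else $g'\leq0$ on $(0,\frac1e)$ and $-g(s)\geq\gamma s(1-s)$ on $(0,1)$.
\end{itemize}
The function $g(s)=|s|^{p-2}s-s$ satisfies them. Indeed, its derivative vanishes at $(p-1)^{-1/(p-2)}$, so the first alternative in (G3) holds for $p\geq3$ and the second for $p\leq3$.

Let $G(s)=\int_0^sg$. By (G1), we have $g'(0)<0$, $sg(s)\geq2G(s)$ for all $s$, and $G(s)<0$ for $0<|s|\leq1$.

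We call a bounded, real, radial solution $u\in H^2$ of \eqref{general} \emph{admissible} if there is $t_1\geq0$ such that
$$u\geq1\ \text{ on }[0,t_1],\qquad|u|\leq1\ \text{ on }[t_1,\infty).$$

\begin{lem}\label{admissible}
Let $u$ be a real radial solution of \eqref{BNLS} that minimizes \eqref{quotient} among radial functions. Then $u$ or $-u$ is admissible.
\end{lem}

\begin{proof}
Since $\int ug(u)=\|\Delta u\|_{L^2}^2>0$, there is a largest $t_1$ with $|u(t_1)|=1$. We may assume $u(t_1)=1$, and then $u'(t_1)\leq0$. Define $\tilde u(t)=1+\int_t^{t_1}|u'|$ for $t\leq t_1$, and $\tilde u=u$ otherwise. Then $\tilde u\in H^2$. The formula $\|\Delta u\|_{L^2}^2=\int(u_{rr}^2+(d-1)r^{-2}u_r^2)dx$ gives $\|\Delta\tilde u\|_{L^2}=\|\Delta u\|_{L^2}$.

Optimizing \eqref{quotient} over dilations shows that $u$ optimizes \eqref{GN} among radial functions, and that $\int u^2=(1-\vartheta)\int|u|^p$. Let
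$$b=\frac p2(1-\vartheta)=1-\frac{(d-4)(p-2)}8\in(0,1].$$
Then
$$\frac{\int|\tilde u|^p}{\int|u|^p}\leq\Big(\frac{\int\tilde u^2}{\int u^2}\Big)^b\leq1+b\Big(\frac{\int\tilde u^2}{\int u^2}-1\Big),$$
which says that $\int G(\tilde u)\leq\int G(u)$.

On $[0,t_1]$ we have $\tilde u\geq1+|u-1|$. Moreover, $G$ increases on $[1,\infty)$, and $G(1+s)>G(1-s)$ for $s>0$, because $g'(1+s)>g'(1-s)$. Thus $G(\tilde u)\geq G(u)$ on $[0,t_1]$, strictly where $u<1$. Hence $u\geq1$ there.
\end{proof}

For an admissible solution, define
$$v=-\Delta u,\quad q=g'(u),\quad U=t^{n-1}u,\quad Y=-t^nu',\quad N=-tv'-(n-1)v.$$
The equation becomes
\begin{equation}\label{system}
u'=-t^{-n}Y,\qquad Y'=t^{n-1}v,\qquad Y''=-t^{n-2}N,\qquad N'=g(u).
\end{equation}

\begin{prop}[Shape of admissible solutions]\label{shape}
There are points $0<t_0<t_1<t_2<t_3<t_4<t_5$ with the following properties.
\begin{enumerate}
\item $Y>0$ on $(0,t_5)$, $Y(t_5)=0$, $u(t_1)=1$ and $u(t_4)=0$.
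\item $Y'>0$ on $(0,t_2)$ and $Y'<0$ on $(t_2,t_5]$.
\item $N>0$ on $(t_0,t_3)$ and $N<0$ on $[0,t_0)\cup(t_3,t_5]$.
\item $\sqrt Y$ is concave on $[t_1,t_5]$.
\item $|u|<\frac12$ and $q\leq0$ on $[t_4,\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
\underline{\textit{Step 1. A pointwise inequality.}}
We argue as is customary for the biharmonic Lane--Emden equation (see \cite{FWX}). Since $u\geq-1$, condition (G1) gives
$$(-\Delta+\sqrt\gamma)\big(v-\sqrt\gamma(u-1)\big)=g(u)-\gamma(u-1)\geq0.$$
The function $v-\sqrt\gamma(u-1)$ tends to $\sqrt\gamma$ at infinity. By the maximum principle,
\begin{equation}\label{pointwise}
v>\sqrt\gamma\,(u-1).
\end{equation}

\underline{\textit{Step 2. Counting signs.}}
Let $z=(u,-Y,-Y',N)$. For $t\geq t_1$,
$$z_1'=t^{-n}z_2,\qquad z_2'=z_3,\qquad z_3'=t^{n-2}z_4,\qquad z_4'=-mz_1,$$
where $m=-g(u)/u\geq0$, and $m>0$ for large $t$. This is a cyclic feedback system in the sense of \cite{MS}. We claim that for $t\geq t_1$, $t>0$, the nonzero entries of $z(t)$ change sign at least twice.

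Otherwise, $z(t)$ or $-z(t)$ lies in
$$O_i=\{z_1,\dots,z_i\geq0\geq z_{i+1},\dots,z_4\}$$
for some $1\leq i\leq4$. A solution in $O_i$ stays there as long as $z_i>0$. Meanwhile $|z_{i-1}|$, with $z_0:=z_4$, is nondecreasing, and strictly increasing for large $t$. Since $z\to0$, the entry $z_i$ must vanish at some time, and then $z\in O_{i-1}$, where $O_0=-O_4$. Repeating this, we reach a time at which $z\in\pm O_4$ and $z_4=0$. At that time,
$$0\geq UN+v\big((n-1)U-Y\big)=t^n(u'v-uv')=\int_t^\infty s^{n-1}\big(v^2-ug(u)\big)ds.$$
The integral is positive, since by ODE uniqueness $u$ does not vanish identically near infinity. This proves the claim.

By \eqref{pointwise}, the functions $u,Y,Y'$ are positive on $(0,t_1+\eta]$ for some $\eta>0$. The claim gives $N>0$ on $[t_1,t_1+\eta]\setminus\{0\}$. Since $N(0)=-(n-1)v(0)<0$, we get $t_1>0$. As $N'=g(u)>0$ on $[0,t_1)$, the function $N$ has exactly one zero $t_0$ there.

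From $t_1$ on, the signs of $z$ run through
$$(+,-,-,+)\to(+,-,+,+)\to(+,-,+,-)\to(-,-,+,-)\to(-,+,+,-).$$
Indeed, in each of these open orthants one entry has nondecreasing modulus. That entry cannot vanish, and $z$ must leave the orthant. The claim allows only one of the other three entries to vanish, and it does so transversally. The four transitions define $t_2,\dots,t_5$, which proves (1)--(3). The last orthant is the negative of the first, so the pattern repeats forever with alternating signs.

\underline{\textit{Step 3. An energy inequality.}}
By \eqref{system},
$$\big(2NY+t^{2-n}Y'^2+2t^nG(u)\big)'=2nt^{n-1}G(u)-(n-2)t^{1-n}Y'^2\leq0$$
on $[t_1,\infty)$. Integrating to infinity gives
\begin{equation}\label{energy}
t^{2-n}(Y'^2-2YY'')\geq-2t^nG(u)\geq0\qquad(t\geq t_1).
\end{equation}
This proves (4).

\underline{\textit{Step 4. Size of the oscillations.}}
Let $a=u(t_3)\in(0,1)$ and $b=-u(t_5)\in(0,1]$. On $[t_3,t_5]$, the function $k=-u'=t^{-n}Y$ is convex in $t$. Since $d(k^2)/du=-2k'$, the function $k^2$ is convex in $u$. It vanishes at $u=-b$, so $k^2/(u+b)$ is nondecreasing in $u$. Comparing this quotient with its value at $u=0$, we find $C>0$ such that
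$$0<-N(t_5)=\int_{-b}^a\frac{-g(u)}k\,du\leq C\int_{-b}^a\frac{-g(s)}{\sqrt{s+b}}\,ds=C\int_0^1(-g(s))\chi(s)\,ds,$$
where $\chi(s)=(s+b)^{-1/2}1_{s<a}-(b-s)^{-1/2}1_{s<b}$. Now $\chi<0$ on $(0,b)$, $\chi\geq0$ on $(b,1)$, and $-g(s)/s$ is nonincreasing. So the last integral is at most
$$\frac{-g(b)}b\int_{-b}^a\frac{s\,ds}{\sqrt{s+b}}=\frac{-2g(b)}{3b}\sqrt{a+b}\,(a-2b).$$
Therefore $b<a/2<1/2$. The same argument applies to each later oscillation, so $|u|\leq b$ on $[t_4,\infty)$. This proves (5) under the first alternative of (G3).

Assume the second alternative. Since $|v|=t^{1-n}|Y'|$ decreases on $[t_3,t_5]$, \eqref{energy} and \eqref{pointwise} give
$$\gamma b^2(1-b)\leq-2G(b)\leq v(t_5)^2\leq v(t_3)^2\leq\gamma(1-a)^2\leq\gamma(1-2b)^2.$$
For $b\in[\frac1e,\frac12)$ we have $b^2(1-b)>0.08>(1-2b)^2$. Hence $b<\frac1e$, and (5) follows.
\end{proof}

On $(0,t_3]$ we introduce the reciprocal logarithmic slope of $u$ and the logarithmic slope of $Y$,
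$$j=\frac UY,\qquad\xi=-\frac{tY'}Y.$$
Since $tU'=(n-1)U-Y$, they satisfy
\begin{equation}\label{jODE}
-tj'=1-(n-1+\xi)j.
\end{equation}

\begin{lem}\label{jbounds}
On $[t_2,t_3]$ we have $\xi\geq0$, $(n-1+\xi)j<1$ and $(n+3\xi)j\leq2$.
\end{lem}

\begin{proof}
Fix $t\in[t_2,t_3]$. Then $\xi=\xi(t)\geq0$. Put $f(r)=(1-\xi r/2)_+$. By concavity of $\sqrt Y$, we have $Y(t(1+r))\leq Y(t)f(r)^2$ as long as $t(1+r)\leq t_5$. Since $u(t)=\int_t^{t_4}s^{-n}Y\,ds$,
$$j<I:=\int_0^\infty f^2(1+r)^{-n}dr.$$
From $f^2\leq e^{-\xi r}\leq(1+r)^{-\xi}$ we get $I\leq(n-1+\xi)^{-1}$. Next, integrating $-(f^3(1+r)^{1-n})'$ gives
$$1=\int_0^\infty f^2(1+r)^{-n}\Big\{\frac{3\xi}2+3(1-f)+(n-1)f\Big\}dr.$$
The expression in braces is at least $\frac{3\xi}2+1+(n-2)f$. If $\xi>0$, the mean of $f$ with respect to $f^2dr$ is $\frac34$, and the decreasing factor $(1+r)^{-n}$ can only raise it. If $\xi=0$, then $f=1$. In both cases,
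$$1\geq I\Big(\frac{3\xi}2+1+\frac34(n-2)\Big)\geq\frac{n+3\xi}2\,I.\qedhere$$
\end{proof}

\section{Non-degeneracy estimates}

Throughout this section, $u$ is admissible and $\cL=\Delta^2-q$. We write $g$ for $g(u)$. Define
$$e(H)=t^{2-n}H''^2-t^{-n}qH^2,\qquad\cQ_0(H)=\int_0^\infty t\,e(H)\,dt,\qquad\cQ_1(H)=\int_0^\infty e(H)\,dt.$$
By \eqref{radialform} in dimensions $d$ and $d+2$, the form $\langle\cL h,h\rangle$ is a fixed positive multiple of $\cQ_0(H)$ when $h=t^{1-n}H$, and of $\cQ_1(H)$ when $h=x_1t^{-n}H$. The translation mode $\partial_{x_1}u$ corresponds to $H=-Y/2$.

On $(0,t_3]$ we set
$$P=\frac{t^{3-n}}{Y^2},\qquad V=\frac{2tN}{Y^3},\qquad c=2gY,\qquad\Gamma(t)=-\int_t^{t_3}c,$$
and $S\omega=-(P\omega')'+V\omega$. Note that $c>0$ on $(0,t_1)$, $c<0$ on $(t_1,t_3]$, and $V>0$ on $(t_0,t_3)$.

\begin{prop}[Removal of the tail]\label{tail}
Let $H\in C_c^\infty(0,\infty)$. On $(0,t_3]$, write $H=Y\psi$ and $\omega=Y^2\psi'$. Then
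\begin{align}
\cQ_1(H)&\geq\int_{t_0}^{t_3}t^{-1}V\omega^2,\label{Q1}\\
\cQ_0(H)&\geq\int_0^{t_3}\big(P\omega'^2+V\omega^2-c\psi^2\big)+Z(H),\label{Q0}
\end{align}
where $Z(H)=\int_{t_4}^{t_5}(t-t_4)e(H)\,dt\geq0$.
\end{prop}

\begin{proof}
Let $E(t)=\int_t^\infty e(H)$. Since $N''=-t^{-n}qY$, the bilinear form associated with $e$ satisfies $e(Y,H)=(N'H-NH')'$. On $[t_4,\infty)$ the form $e$ is nonnegative, and $N'(t_4)=0$. By the Cauchy--Schwarz inequality,
$$E(t_4)\geq\frac{\big(\int_{t_4}^\infty e(Y,H)\big)^2}{\int_{t_4}^\infty e(Y)}=\Big(\frac N{Y'}H'^2\Big)(t_4).$$
On $[t_3,t_4]$ we have $N,N'\leq0$ and $Y'<0<Y$. Thus $F:=\frac N{Y'}H'^2-\frac{N'}YH^2\geq0$. Expanding the squares shows that
$$e(H)+F'=t^{2-n}\Big(H''-\frac{Y''}{Y'}H'\Big)^2+\frac{N'}{Y'}\Big(H'-\frac{Y'}YH\Big)^2\geq0.$$
It follows that $E\geq F\geq0$ on $[t_3,t_4]$.

On $(0,t_3]$ we substitute $H''=\omega'/Y+Y''\psi$ and obtain
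$$e(H)=t^{-1}(P\omega'^2+V\omega^2)+B',\qquad B=(N'Y-NY')\psi^2-2NY\psi\psi'.$$
Since $N(t_3)=0$, we have $B(t_3)=-F(t_3)\geq-E(t_3)$. Hence
$$\cQ_1(H)\geq\int_0^{t_3}t^{-1}(P\omega'^2+V\omega^2).$$
On $(0,t_0]$, the positive function $Y'$ satisfies
$$-(t^{-1}PY'')'+t^{-1}VY'=g/Y^2>0,\qquad Y''(t_0)=0.$$
By Picone's identity, the integral over $(0,t_0)$ is nonnegative. This proves \eqref{Q1}.

For \eqref{Q0}, write
\begin{align*}
\cQ_0(H)&=\int_0^{t_3}t\,e(H)+t_3E(t_3)+\int_{t_3}^\infty E\\
&=\int_0^{t_3}(P\omega'^2+V\omega^2-B)+t_3(B+E)(t_3)+\int_{t_3}^\infty E.
\end{align*}
Here $B=c\psi^2-(NY\psi^2)'$, the middle term is nonnegative, and the last term is at least $\int_{t_4}^\infty(t-t_4)e(H)\geq Z(H)$.
\end{proof}

Our comparison function is the Wronskian
$$\omega_0=UY'-U'Y=-Y^2j'.$$
Put $\Omega=t^{2-n}\omega_0$ and
\begin{gather}
A=-t^{3-n}U''=t^{1-n}Y\big\{n-2-\xi-(n-1)(n-2)j\big\},\label{defA}\\
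\sigma_0=2NY+AY'-(n-2)NU+tgU.\nonumber
\end{gather}
The first expression for $A$ defines $A$ and $\sigma_0$ for all $t>0$. The following identities are verified in Appendix \ref{identities}:
\begin{gather}
A'=-N,\qquad P\omega_0'=\frac{A-tNj}Y,\qquad S\omega_0=\frac{\sigma_0}{Y^2},\label{id1}\\
\sigma_0'=2gU-(uq-g)Y,\label{id2}\\
-t^nu^2\Big(\frac{\Omega'}{t^{n-1}u^2}\Big)'+\frac{2v}u\,\Omega=\sigma_0.\label{id3}
\end{gather}
The next lemma combines a Pohozaev identity with a maximum principle for the flux $\Omega$, as is done for positive solutions in \cite{AA}.

\begin{lem}[A positive supersolution]\label{super}
We have $\sigma_0>0$ and $\omega_0>0$ on $(0,t_3]$.
\end{lem}

\begin{proof}
Since $\sigma_0(0)=0$, integrating \eqref{id2} gives
$$\sigma_0(t)=t^n\big(ug-2G(u)\big)+\int_0^ts^{n-1}\Phi(u(s))\,ds,\qquad\Phi(s)=2nG(s)-(n-2)sg(s).$$
The first term is nonnegative, and the integral tends to zero as $t\to\infty$. For $0<|s|\leq1$ we have $\Phi\leq4G<0$. On $(1,\infty)$,
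$$\Phi'(s)=g(s)\Big\{n+2-(n-2)\frac{sg'(s)}{g(s)}\Big\}$$
changes sign at most once, from negative to positive, by (G2). Hence $\Phi(u(t))$ changes sign exactly once, from positive to negative. Thus the integral is positive for every $t>0$, and $\sigma_0>0$.

On $[t_2,t_3]$, we have $\omega_0>0$ by \eqref{jODE} and Lemma \ref{jbounds}. On $(0,t_2)$ we have $v/u>0$, so \eqref{id3} excludes a nonpositive interior minimum of $\Omega$. Since $\Omega(0)=0<\Omega(t_2)$, we get $\Omega>0$ there.
\end{proof}

The natural boundary condition in \eqref{Q0} is $\omega'(t_3)=0$, whereas $\omega_0'(t_3)$ may be negative. The following estimate compensates for this. Define
$$\Theta(\tau)=(P\omega_0')(\tau)+\int_\tau^{t_3}V\omega_0.$$

\begin{lem}[Main estimate]\label{key}
We have $\omega_0'(t_0)>0$, and hence $\Theta(t_0)>0$. If $t_0<\tau<t_1$ and $\Gamma(\tau)\leq0$, then $\Theta(\tau)>0$.
\end{lem}

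\begin{proof}
\underline{\textit{Step 1. A lower bound for $A$.}}
Define
$$w=1\ \text{ on }[t_0,t_2),\qquad w=1-\big(1-(n-2)j(t_3)\big)(t/t_3)^{n-2}\ \text{ on }[t_2,t_3].$$
By \eqref{defA} and the inequality $1-(n-1)j\geq\xi j$ of Lemma \ref{jbounds},
$$A(t_3)\geq\big(1-(n-2)j(t_3)\big)t_3^{2-n}Y'(t_3).$$
Since $Y'(t_3)=-\int_{t_2}^{t_3}t^{n-2}N$ and $A'=-N$, we obtain
\begin{equation}\label{Abound}
A(t)\geq\int_t^{t_3}Nw\qquad(t_0\leq t\leq t_2).
\end{equation}
On $[t_2,t_3]$, the function $t^{2-n}(w-(n-2)j)$ has derivative $-(n-2)t^{1-n}(1+\xi)j\leq0$, and it vanishes at $t_3$. Thus $w\geq(n-2)j\geq0$ there. In particular $A>0$ on $[t_0,t_2)$, and $\omega_0'(t_0)>0$ by \eqref{id1}.

The function $v$ decreases on $(0,t_1]$ because $-\Delta v>0$, and on $[t_1,t_2]$ because $tv'=-N-(n-1)v$. Hence $Y\geq t^nv/n$, that is, $-\xi\leq n$ on $(0,t_2]$. Together with $A>0$ and \eqref{defA}, this gives
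\begin{equation}\label{jsmall}
(n-2)j<2\qquad\text{on }[t_0,t_2).
\end{equation}

\underline{\textit{Step 2. Use of the hypothesis.}}
Let $t_0<\tau<t_1$ and $\Gamma(\tau)\leq0$. Put $Y_*=Y(t_2)$, the maximum of $Y$ on $(0,t_3]$. Integrating $\Gamma(\tau)=-2\int_\tau^{t_3}N'Y$ by parts, we find
$$(NY)(\tau)+\int_\tau^{t_2}NY'\leq\int_{t_2}^{t_3}N|Y'|<N(t_2)Y_*.$$
The function $N$ increases up to $t_1$ and then decreases. So the left side is at least $\min\{N(\tau),N(t_2)\}Y_*$, and this minimum must be $N(\tau)$. Therefore
\begin{equation}\label{Nbounds}
N\geq N(\tau)\ \text{ on }[\tau,t_2],\qquad\int_{t_2}^{t_3}N|Y'|\geq N(\tau)Y_*.
\end{equation}

\underline{\textit{Step 3. Conclusion.}}
Set
$$J=\frac{tj}Y,\qquad\rho=\frac w{Y(\tau)}-\frac{2tj'}Y>0.$$
By \eqref{id1} and \eqref{Abound},
\begin{equation}\label{Thetabound}
\Theta(\tau)\geq\int_\tau^{t_3}N\rho-N(\tau)J(\tau).
\end{equation}
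On $[\tau,t_2)$ we have $Y\geq Y(\tau)$. Thus \eqref{jODE} and \eqref{jsmall} give
$$Y(\rho+J')\geq1-tj'+(1+\xi)j=2-(n-2)j>0.$$
With \eqref{Nbounds}, this yields
\begin{equation}\label{part1}
\int_\tau^{t_2}N\rho>N(\tau)\big(J(\tau)-J(t_2)\big).
\end{equation}

On $[t_2,t_3]$, Step 1 and Lemma \ref{jbounds} give
$$Y_*\rho\geq(n-2)j-2tj'=2-(n+2\xi)j\geq\max\{-tj',\,\xi j\}.$$
Consider the decreasing function $\varphi=\min\{j,\ j(t_2)Y/Y_*\}$. Almost everywhere, $-t\varphi'$ equals either $-tj'$ or $\xi\varphi\leq\xi j$. Hence $Y_*\rho\geq-t_2\varphi'$, and
$$\int_{t_2}^t\rho\geq\frac{t_2}{Y_*}\big(j(t_2)-\varphi(t)\big)\geq\frac{J(t_2)}{Y_*}\int_{t_2}^t|Y'|\qquad(t_2\leq t\leq t_3).$$
Integrate this against $-N'(t)\,dt\geq0$, and use $N(t_3)=0$ and \eqref{Nbounds}. We get
\begin{equation}\label{part2}
\int_{t_2}^{t_3}N\rho\geq\frac{J(t_2)}{Y_*}\int_{t_2}^{t_3}N|Y'|\geq N(\tau)J(t_2).
\end{equation}
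Inserting \eqref{part1} and \eqref{part2} into \eqref{Thetabound} proves the lemma.
\end{proof}

\begin{prop}[Index of the reduced form]\label{index}
Let $0<\delta<t_0$ and $X=\{\psi\in H^2(\delta,t_3):\psi'(\delta)=0\}$. The form
$$\int_\delta^{t_3}\big(P\omega'^2+V\omega^2-c\psi^2\big),\qquad\omega=Y^2\psi',$$
is not negative definite on any two-dimensional subspace of $X$.
\end{prop}

\begin{proof}
\underline{\textit{Step 1. An eigenvalue problem.}}
Let $\omega\in H^1(\delta,t_3)$ with $\omega(\delta)=0$. Picone's identity gives
$$\int_\delta^{t_0}(P\omega'^2+V\omega^2)\geq\int_\delta^{t_0}\frac{\sigma_0\,\omega^2}{Y^2\omega_0}+\Big(\frac{P\omega_0'}{\omega_0}\omega^2\Big)(t_0).$$
By Lemmas \ref{super} and \ref{key}, and since $V>0$ on $(t_0,t_3)$, the form $\int_\delta^{t_3}(P\omega'^2+V\omega^2)$ is positive definite on such functions, hence coercive in $H^1$. Testing with negative parts, we see that $S$ obeys the maximum principle on every subinterval, with Dirichlet data or with the condition $\omega'(t_3)=0$.

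Let $\bar\psi$ be the mean of $\psi$ on $(t_1,t_3)$ with respect to $|c|\,dt$. Then
$$\mathcal B(\psi)=\int_\delta^{t_3}(P\omega'^2+V\omega^2)+\Gamma(t_1)\bar\psi^2$$
is the square of an equivalent norm on $X$. For $\phi\in\mathcal H:=L^2((\delta,t_1),c\,dt)$, define $K\phi\in X$ by
$$\mathcal B(K\phi,\chi)=\int_\delta^{t_1}c\phi\chi\qquad\text{for all }\chi\in X.$$
By restriction, $K$ is a compact, self-adjoint, nonnegative operator on $\mathcal H$.

Suppose that the proposition fails. Since $\Gamma(t_1)\bar\psi^2\leq\int_{t_1}^{t_3}|c|\psi^2$, we have $\mathcal B(\psi)<\|\psi\|_{\mathcal H}^2$ for all nonzero $\psi$ in a two-dimensional space. So the second eigenvalue $\kappa$ of $K$ exceeds $1$.

Let $\psi=K\phi$. Taking $\chi=1$ gives $\Gamma(t_1)\bar\psi=\int_\delta^{t_1}c\phi$. An integration by parts then yields
\begin{equation}\label{BVP}
S\omega=\frac\sigma{Y^2},\quad\omega(\delta)=\omega'(t_3)=0,\quad
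\sigma(t)=\begin{cases}-\int_\delta^tc\phi,&t\leq t_1,\\ -\bar\psi\,\Gamma(t),&t\geq t_1,\end{cases}
\end{equation}
where $\sigma$ is continuous.

\underline{\textit{Step 2. An eigenfunction with one sign change.}}
We use the classical variation-diminishing argument (see \cite{GK}). If $0\not\equiv\phi\geq0$, then $\bar\psi>0$ and $\sigma\leq0$. So $\psi$ is nonincreasing and positive on $[\delta,t_1]$. Thus the largest eigenvalue of $K$ is simple and has a positive eigenfunction $\phi_1$.

Say that a function has type $(-,+)$ on an interval if it is $\leq0$ to the left of some point and $\geq0$ to its right, the point being allowed to be an endpoint. Define type $(+,-)$ likewise. We claim that $K$ preserves type $(-,+)$ on $(\delta,t_1)$. Let $\phi$ be of this type. Then $\sigma$ first increases and then decreases on $[\delta,t_1]$.

If $\bar\psi\leq0$, then $\sigma\geq0$. Hence $\omega\geq0$ and $\psi$ is nondecreasing, as required.

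If $\bar\psi>0$, then $\sigma$ has type $(+,-)$ on $[\delta,t_3]$, with a transition point $\tau<t_1$. The maximum principle shows that $\omega$ also has type $(+,-)$. Indeed, if $\omega(\tau)\geq0$, apply it on $[\delta,\tau]$ and beyond the first zero of $\omega$ in $[\tau,t_3]$. If $\omega(\tau)<0$, apply it on $[\tau,t_3]$ and up to the last zero of $\omega$ before $\tau$. Therefore $\{\psi>0\}$ is an interval. It meets $(t_1,t_3)$, and the claim follows.

The functions $\phi_1(1_{t>a}-c_a)$, with $c_a\in(0,1)$ chosen to make them orthogonal to $\phi_1$, have type $(-,+)$ and span a dense subspace of $\phi_1^\perp$. Choose one, say $\phi$, with a nonzero component in the eigenspace of $\kappa$. Then $\kappa^{-m}K^m\phi$ converges to an eigenfunction $\psi$ of type $(-,+)$. It is orthogonal to $\phi_1$, so it takes both signs on $(\delta,t_1)$.

From now on, $\psi=K(\psi/\kappa)\in X$ is this eigenfunction, and $\omega,\sigma$ are given by \eqref{BVP} with $\phi=\psi/\kappa$. We have $\bar\psi>0$, since otherwise $\psi$ would be nondecreasing and hence positive on $(t_1,t_3)$. Thus there is $\tau\in(\delta,t_1)$ such that
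$$0\not\equiv\sigma\geq0\ \text{ on }[\delta,\tau],\qquad\sigma\leq0\ \text{ on }[\tau,t_3].$$

\underline{\textit{Step 3. Comparison with $\omega_0$.}}
Let $\zeta=\omega/\omega_0$ and $M=\max_{[\delta,\tau]}\zeta$. Then $M>0$, because $\psi$ passes from negative to positive values in $(\delta,\tau)$. Let $j_*$ be the mean of $j$ on $(\delta,\tau)$ with respect to $c\,dt$. On this interval, $\psi+M(j-j_*)$ is nonincreasing and has mean zero. Its partial integrals are therefore nonnegative, which means that
$$\kappa\sigma(t)\leq M\int_\delta^tc(j-j_*)\qquad(\delta\leq t\leq\tau).$$
By \eqref{id2}, the function $\sigma_0(t)-\int_\delta^tc(j-j_*)$ has derivative
$$gY\Big(2j_*+1-\frac{ug'(u)}{g(u)}\Big),$$
which has type $(+,-)$ by (G2). The function is positive at $\delta$ and at $\tau$, and hence in between. Since $\kappa>1$ and $\sigma\geq0$, we conclude that $\sigma<M\sigma_0$ on $[\delta,\tau]$.

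Thus $M\omega_0-\omega\geq0$ is a strict supersolution of $S$ on $[\delta,\tau]$. It vanishes somewhere, but it cannot vanish at $\delta$ or in the interior. Hence $\zeta(\tau)=M$ and $\zeta'(\tau)\geq0$. On $[\tau,t_3]$,
$$(P\omega_0^2\zeta')'=\frac{\omega\sigma_0-\omega_0\sigma}{Y^2}>0$$
as long as $\omega>0$. It follows that
\begin{equation}\label{zeta}
\zeta>0\quad\text{and}\quad\zeta'\geq0\qquad\text{on }[\tau,t_3].
\end{equation}

\underline{\textit{Step 4. The contradiction.}}
By \eqref{zeta}, $\psi$ increases on $[\tau,t_3]$, so $\psi\leq\bar\psi$ on $[\tau,t_1]$. Since $\sigma(\tau)=0$,
$$\bar\psi\,\Gamma(t_1)=\kappa^{-1}\int_\tau^{t_1}c\psi\leq\bar\psi\int_\tau^{t_1}c.$$
This says that $\Gamma(\tau)\leq0$. By Lemma \ref{key}, $\Theta(s)>0$ for $s=\max\{\tau,t_0\}$. On the other hand, $S\omega\leq0$ and $V\geq0$ on $[s,t_3]$. Integrating, and using $\omega'(t_3)=0$ and \eqref{zeta}, we obtain
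$$0\geq(P\omega')(s)+\int_s^{t_3}V\omega\geq\zeta(s)\Theta(s)>0,$$
a contradiction.
\end{proof}

\begin{prop}[Non-degeneracy]\label{nondeg}
For every admissible solution, $\cQ_1\geq0$ and
$$\Ker\cL=\operatorname{span}\{\partial_{x_1}u,\dots,\partial_{x_d}u\}.$$
\end{prop}

\begin{proof}
We treat each angular degree separately. By density, \eqref{Q1} holds on the whole form domain in degree one. If $\cQ_1(H)=0$, then $H$ solves the linearized equation and is a multiple of $Y$ on $(t_0,t_3)$. By ODE uniqueness, it is a multiple of $Y$ everywhere. In degrees at least two, \eqref{sectors} shows that the form is strictly larger than in degree one, so there is no kernel.

Suppose that $h=t^{1-n}H\neq0$ is a radial element of the kernel. Since $q<0$ near $t_4$ and $H$ does not vanish on an interval, $Z(H)>0$. By convexity of $g$,
$$\cQ_0(U)=\int_0^\infty t^{n-1}(g-qu)u\,dt<0.$$
Since $\cQ_0(aU+bH)=a^2\cQ_0(U)$, the form $\cQ_0-Z$ is negative definite on the span of $U$ and $H$. It is continuous for the $H^2(\R^d)$ norm, so it is also negative definite on a two-dimensional subspace of $C_c^\infty(\delta,\infty)$ for some $0<\delta<t_0$. By \eqref{Q0}, this contradicts Proposition \ref{index}.
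\end{proof}

\section{Uniqueness by continuation}

\begin{prop}[Uniqueness]\label{unique}
Equation \eqref{BNLS} has at most one admissible solution.
\end{prop}

\begin{proof}
\underline{\textit{Step 1. The deformation.}}
Suppose that there are two, both bounded by $M_0$. For $1\leq M\leq M_0$, let $g^M$ be the odd function that equals $s^{p-1}-s$ on $[0,M]$ and continues along its tangent line for $s>M$. First decrease $M$ from $M_0$ to $1$. Then pass by convex combinations from $g^1$ to the odd function given by
$$g_*(s)=\gamma\big(|s-\tfrac12|-\tfrac12\big)\qquad(s\geq0).$$
This gives a uniformly Lipschitz family $g_\lambda$, $0\leq\lambda\leq1$, with $\lambda\mapsto g_\lambda'$ continuous in $L^\infty$. Each $g_\lambda$ satisfies (G1)--(G3), because $g_*=g^1$ on $[1,\infty)$ and $g_*$ satisfies both alternatives of (G3).

Let $\mathcal A\subset[0,1]\times H^2_{rad}$ be the set of pairs $(\lambda,u)$ such that $u$ is admissible for $g_\lambda$. It has at least two points over $\lambda=0$.

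\underline{\textit{Step 2. $\mathcal A$ is locally a graph.}}
Let $(\lambda_0,u)\in\mathcal A$. The operator $\cL:H^2_{rad}\to H^{-2}_{rad}$ is a compact perturbation of $\Delta^2-g_{\lambda_0}'(0)$, so it is invertible by Proposition \ref{nondeg}. Write
$$g_\lambda(w_1)-g_\lambda(w_2)=(q+m)(w_1-w_2),\qquad q+m=\int_0^1g_\lambda'\big(sw_1+(1-s)w_2\big)ds.$$
The function $m$ is uniformly bounded. Since $\{|u|=\frac12\}$ is a null set, $m\to0$ in measure as $\lambda\to\lambda_0$ and $w_1,w_2\to u$ in $H^2$. Thus multiplication by $m$ tends to zero in norm from $H^2$ to $H^{-2}$.

For $\lambda$ near $\lambda_0$, the map $w\mapsto w-\cL^{-1}(\Delta^2w-g_\lambda(w))$ is therefore a contraction of a small ball about $u$. Its fixed point depends continuously on $\lambda$ in $H^2$ and, by elliptic estimates, in $W^{1,\infty}$. The fixed point is admissible, because $u>1$ on $[0,t_1)$, $u'(t_1)<0$ and $|u|<1$ on $(t_1,\infty)$.

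\underline{\textit{Step 3. $\mathcal A$ is compact.}}
Choose $s_1\in(\frac12,1)$ and $c_0>0$ such that, for all $\lambda$,
$$g_\lambda'\geq\gamma/2\ \text{ on }(s_1,\infty),\qquad-sg_\lambda(s)\geq c_0s^2\ \text{ for }|s|\leq s_1.$$
Let $(\lambda_i,u_i)\in\mathcal A$ with $\lambda_i\to\lambda$. By Proposition \ref{shape}, $\{|u_i|>s_1\}$ is a ball on which $q\geq\gamma/2$. Testing $\cQ_1\geq0$ with a dilated bump function shows that all these balls lie in a fixed ball $D$.

If $u_i(0)\to\infty$, then a subsequence of $u_i/u_i(0)$ converges in $C^3_{loc}$ to a radial function $w$ with $|\Delta^2w|\leq C|w|$, $w(0)=1$ and $w=0$ outside $D$. This contradicts ODE uniqueness. So the $u_i$ are uniformly bounded. The identity
\begin{equation}\label{Nehari}
\|\Delta u_i\|_{L^2}^2+c_0\int_{D^c}u_i^2+\int_{D^c}\big(-u_ig_{\lambda_i}(u_i)-c_0u_i^2\big)=\int_Du_ig_{\lambda_i}(u_i)
\end{equation}
then bounds them in $H^2$. A subsequence converges weakly in $H^2$ and locally uniformly to a solution $u$, which is admissible for $g_\lambda$.

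The limit also satisfies \eqref{Nehari}. The right side converges, and each of the three terms on the left is lower semicontinuous. So each of them converges, and $u_i\to u$ in $H^2$.

\underline{\textit{Step 4. The endpoint.}}
By Steps 2 and 3, the number of points of $\mathcal A$ over $\lambda$ is finite and independent of $\lambda$. Let $u,\tilde u$ be admissible for $g_*$, with $u(T)=\tilde u(\tilde T)=\frac12$ and $T\leq\tilde T$. Then $q=\gamma$ on $(0,T)$ and $q=-\gamma$ on $(T,\infty)$, and similarly for $\tilde u$.

If $T<\tilde T$, then $\tilde\cQ_1(Y)<\cQ_1(Y)=0$, which contradicts Proposition \ref{nondeg}. Thus $T=\tilde T$, and the two linearized operators coincide. By the same proposition, $\tilde u'$ is a multiple of $u'$. Both functions vanish at infinity and equal $\frac12$ at $T$, so $\tilde u=u$. Hence there is at most one point over $\lambda=1$, contrary to Step 1.
\end{proof}

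\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{phase}, Proposition \ref{symmetry} and Lemma \ref{admissible}, every ground state is admissible after a translation and a phase shift. Proposition \ref{unique} gives uniqueness. Proposition \ref{nondeg} and Lemma \ref{phase} identify the two kernels. Finally, minimizing \eqref{quotient} over dilations shows that the optimizers of \eqref{GN} are the nonzero multiples of dilates of ground states.
\end{proof}

\section{Proof of Theorem \ref{application}}

We follow the scheme of \cite{CHS}. Let $W\subset H^2(\R^d;\R)$ be the subspace of functions that are $L^2$-orthogonal to all $\partial_{x_i}Q$. By Theorem \ref{main} and the Fredholm alternative,
\begin{equation}\label{coercive}
\|\cL^+h\|_{H^{-2}}\gtrsim\|h\|_{H^2}\qquad(h\in W).
\end{equation}
The nonlinearity is $C^1$ from $H^2$ to $H^{-2}$. Applying \eqref{coercive} to the difference of two solutions, we find $\eta>0$ such that, for small $|\beta|$, equation \eqref{mixed} has at most one solution in
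$$\mathcal U=\{u\in W:\|u-Q\|_{H^2}<\eta\}.$$

Let $u_i$ be ground states with $\beta_i\to0$. The proof of Lemma \ref{phase} applies to them, so we may take them real. They form a minimizing sequence for \eqref{quotient}, with $\|u_i\|_{L^p}^{p-2}\to\mathcal C$. By compactness and Theorem \ref{main}, they converge to $Q$ in $H^2$ after translations and changes of sign. By the implicit function theorem, a further small translation places them in $\mathcal U$.

Hence, for small $|\beta|$, every ground state agrees up to translation and phase shift with the only solution $Q_\beta\in\mathcal U$. Since $\mathcal U$ is rotation invariant, $Q_\beta$ is radial. The estimate \eqref{coercive} persists for the corresponding linearized operator at $Q_\beta$. Its kernel therefore has dimension at most $d$, and it is spanned by the $\partial_{x_i}Q_\beta$. The other kernel is given by the proof of Lemma \ref{phase}. \qed

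\appendix

\section{Differential identities}\label{identities}

From $tU'=(n-1)U-Y$ we get $tU''=(n-2)U'-Y'$. Hence
$$A=t^{2-n}Y'+(n-2)t^{1-n}Y-(n-1)(n-2)u,$$
which is \eqref{defA}. Differentiating and using \eqref{system} gives $A'=-N$. Since $\omega_0'=UY''-U''Y$, we have $P\omega_0'=(AY-tNU)/Y^2$, and therefore
$$Y^2S\omega_0=NY+AY'+(tN)'U-tNU'=\sigma_0.$$
This proves \eqref{id1}.

In computing $\sigma_0'$, we use $AY''=tNU''=N((n-2)U'-Y')$. The terms containing $N$ cancel, and
$$\sigma_0'=2gY-(n-3)gU+tgU'+tqu'U=gY+2gU-quY.$$
This is \eqref{id2}.

Finally, let $y=-tu'$. Then $\Omega=t^n(uy'-u'y)$ and $\Delta y=(tv)'$, so
$$\Omega'=t^{n-1}(u\Delta y-y\Delta u)=t^{n-1}u^2(tv/u)'.$$
Thus the left side of \eqref{id3} is $t^n\{-u^2(tv/u)''+2uv(y/u)'\}$. Using $tu''=-v-nu'$ and $tv''=-g-nv'$, this becomes
$$t^n\big\{v^2+2tu'v'+nu'v+(n-2)uv'+ug\big\}.$$
Substituting the definitions of $U,Y,N,A$ into $\sigma_0$ gives the same expression.

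\begin{thebibliography}{99}

\bibitem{AA} B. Aceit\'on and S. Alarc\'on, \emph{Uniqueness, nondegeneracy and sharp radial coercivity for mixed-dispersion Schr\"odinger equations}, arXiv:2612.38499.

\bibitem{BCSN} D. Bonheure, J.-B. Cast\'eras, E. Moreira dos Santos and R. Nascimento, \emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 50 (2018).

\bibitem{BN} D. Bonheure and R. Nascimento, \emph{Waveguide solutions for a nonlinear Schr\"odinger equation with mixed dispersion}, in Contributions to Nonlinear Elliptic Equations and Systems, Birkh\"auser, 2015.

\bibitem{BL} T. Boulenger and E. Lenzmann, \emph{Blowup for biharmonic NLS}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{CHS} W. Choi, Y. Hong and J. Seok, \emph{Uniqueness and symmetry of ground states for higher-order equations}, Calc. Var. Partial Differential Equations 57 (2018).

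\bibitem{FWX} M. Fazly, J. Wei and X. Xu, \emph{A pointwise inequality for the fourth-order Lane--Emden equation}, Anal. PDE 8 (2015).

\bibitem{FIP} G. Fibich, B. Ilan and G. Papanicolaou, \emph{Self-focusing with fourth-order dispersion}, SIAM J. Appl. Math. 62 (2002).

\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{GK} F. R. Gantmacher and M. G. Krein, \emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}, AMS Chelsea, 2002.

\bibitem{G} Q. Guo, \emph{Scattering for the focusing $L^2$-supercritical and $\dot H^2$-subcritical biharmonic NLS equations}, arXiv:1504.02853.

\bibitem{GP} Q. Guo and Y. Pu, \emph{Nondegeneracy and uniqueness of positive finite-energy solutions of the Lane--Emden system with positive mass}, arXiv:2612.27695.

\bibitem{K} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

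\bibitem{LaS} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973).

\bibitem{LS} E. Lenzmann and J. Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, arXiv:1805.06294.

\bibitem{LW} E. Lenzmann and T. Weth, \emph{Symmetry breaking for ground states of biharmonic NLS via Fourier extension estimates}, arXiv:2110.10782.

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{MS} J. Mallet-Paret and H. L. Smith, \emph{The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems}, J. Dynam. Differential Equations 2 (1990).

\bibitem{PS} B. Pausader and S. Shao, \emph{The mass-critical fourth-order Schr\"odinger equation in high dimensions}, arXiv:0906.1547.

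\end{thebibliography}

\end{document}
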